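\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb{R}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks

\begin{document}

\title[Regularity for subsonic-sonic flows]{Optimal regularity and sonic sets for subsonic-sonic potential flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35B65, 35J70, 76G25, 76H05}
\keywords{Potential flow; subsonic-sonic limit; sonic set; normalized $p$-Laplacian; intrinsic scaling; optimal regularity.}

\begin{abstract}
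We study weak solutions of the steady potential flow equation
$$
\dive\big(\rho(|Du|^2)Du\big)=0,\qquad |Du|\le 1,
$$
where $1$ is the critical speed, so that the flow may be sonic but is nowhere supersonic. Such solutions arise as limits of subsonic flows past a body or through a nozzle. The compactness arguments that produce them leave open how regular they are and where they are sonic. We answer both questions in the interior of the fluid. In every dimension the velocity is H\"older continuous, and the sonic set consists of flat cross-sections orthogonal to the flow. In dimensions $n\le4$ the potential is of class $C^{2,1}$, which is optimal. As a consequence, a subsonic-sonic flow past a body without handles is smooth and strictly subsonic off the body, provided that the free stream is subsonic.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be open, $n\ge2$. The subject of this paper is the interior regularity of weak solutions to
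\begin{equation}\label{main}
\dive\big(\rho(|Du|^2)Du\big)=0,\qquad |Du|\le1\quad\text{in }\Omega .
\end{equation}
Here $Du$ is the velocity of a steady irrotational gas, and the density $\rho$ is given by Bernoulli's law. For a polytropic gas,
\begin{equation}\label{poly}
\rho(q^2)=\Big(\frac{\gamma+1}{2}-\frac{\gamma-1}{2}\,q^2\Big)^{\frac1{\gamma-1}},\qquad\gamma>1 .
\end{equation}
The flow is subsonic where $|Du|<1$ and sonic where $|Du|=1$. In terms of the Mach number $\mathrm{Ma}$, smooth solutions satisfy
$$
\Delta u+(p-2)\Big\langle D^2u\frac{Du}{|Du|},\frac{Du}{|Du|}\Big\rangle=0,\qquad p=2-\mathrm{Ma}^2 .
$$
Thus \eqref{main} is a normalized $p$-Laplace equation whose exponent depends on the gradient. At a sonic point $p=1$, and there is no diffusion along the streamline.

Strictly subsonic flows are well understood. Shiffman \cite{Shi52} and Bers \cite{Ber54} proved that a smooth subsonic flow past a planar profile exists up to a critical value of the speed at infinity, and that the maximal Mach number tends to one as this value is approached; see also \cite{Ber58}. Bodies in space were treated by Finn-Gilbarg \cite{FG57} and Dong-Ou \cite{DO93}, and nozzles by Xie-Xin \cite{XX07} and Du-Xin-Yan \cite{DXY11}. The elliptic estimates in these works degenerate at the critical value. A limit flow was obtained by compensated compactness, by Chen-Dafermos-Slemrod-Wang \cite{CDSW07} and Xie-Xin \cite{XX07} in the plane, and by Huang-Wang-Wang \cite{HWW11} and Chen-Huang-Wang \cite{CHW16} in higher dimensions. It is a weak solution of \eqref{main}, and the method gives neither its smoothness nor the position of its sonic points. For planar flows that are assumed to be smooth, the sonic points were located by Gilbarg-Shiffman \cite{GS54} and Wang-Xin \cite{WX16}; in particular, interior sonic points lie on straight sonic segments. Wang-Xin \cite{WX13,WX21} also constructed continuous and Lipschitz subsonic-sonic flows in classes of planar nozzles, working in the potential-stream function plane.

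Equation \eqref{main} is also the Euler-Lagrange equation of a strictly convex functional whose Hessian degenerates on the unit sphere. For $n=2$, the continuity of $Du$ therefore follows from the work of De Silva-Savin \cite{DS10}, which has been extended by Lacombe-Lamy \cite{LL24} and Lamy-Tione \cite{LT26}. These arguments are two-dimensional. In higher dimensions, Colombo-Figalli \cite{CF14} proved continuity of the gradient outside a convex set containing the degeneracy, but for \eqref{main} such a set contains every admissible velocity. Mooney \cite{Moo20} showed that a degeneracy on a subset of a sphere can produce Lipschitz minimizers that are not $C^1$. We know of no published H\"older estimate for the velocity of a general weak solution of \eqref{main}, even in the plane.

Our starting point is the scheme of Jin-Silvestre \cite{JS17} and Imbert-Jin-Silvestre \cite{IJS19}, in the form used by Fang-Zhang \cite{FZ23} for normalized $p$-Laplace evolutions with nonhomogeneous degeneracy. It rests on a dichotomy for solutions with $|Du|\le1$. If $Du\cdot e$ stays away from $1$ on a definite portion of a cylinder, then it does so everywhere in a smaller, intrinsically scaled cylinder. Otherwise $Du$ is close to the unit vector $e$ in measure, and the solution is a small perturbation of a linear function.

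We adapt this scheme to \eqref{main} and obtain H\"older estimates, the structure of the sonic set and, for $n\le4$, the optimal regularity. Three points need new arguments. First, the unit vectors are now the degenerate states, so the second alternative does not end the iteration. When $1-Du\cdot e$ has size $h$, we continue in cylinders that are flattened by the factor $\sqrt h$ in the direction $e$, and $e$ changes from step to step. In these cylinders we pass from measure to pointwise information uniformly in $h$. To do so we use a scaled form of a device from \cite{DS10}, namely differentiating in several nearby directions.

Second, a sonic half-space can be adjacent to a subsonic region, so the first alternative is false as stated. It becomes true when the portion is measured on the hyperplane orthogonal to $e$ (Lemma \ref{lem:improve}). The reason is that functions in $H^{1/2}$ cannot jump, a fact which also underlies the isoperimetric lemma of Caffarelli-Vasseur \cite{CV10}.

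Third, the optimal regularity requires a Harnack inequality for $1-Du\cdot e$ on this hyperplane. Its main ingredient is a differential inequality for the $L^2$ norm of $1-|Du|^2$ on the level sets of $u$. This inequality comes from an identity of Sternberg-Zumbrun type \cite{SZ98} and plays the role of the Herrero-Pierre estimate \cite{HP85} for fast diffusion. The passage from there to the Harnack inequality is modelled on the theory of singular parabolic equations \cite{DGV12}. For an earlier use of parabolic techniques in anisotropic elliptic equations, see \cite{LS09}.

Section \ref{sec2} gives the hypotheses and the statements. Section \ref{sec3} collects the energy estimates and their first consequences. The H\"older estimate and the description of the sonic set are proved in Section \ref{sec4}, and the optimal estimates in Section \ref{sec5}. Two computations are deferred to Sections \ref{sec6} and \ref{sec7}.

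\section{Main results}\label{sec2}

Throughout the paper $\rho\in C^\infty([0,1])$ is positive, and the mass flux $m(q):=q\rho(q^2)$ satisfies
\begin{equation}\label{hyp}
m'>0\ \text{ on }[0,1),\qquad m(1)=1,\qquad m'(1)=0,\qquad m''(1)<0 .
\end{equation}
These conditions hold for \eqref{poly} and for the isothermal law $\rho(q^2)=e^{(1-q^2)/2}$. A constant is called universal if it depends only on $n$ and $\rho$. The letters $c,C$ denote such constants, further dependence is shown by subscripts, and $f\simeq g$ means $cg\le f\le Cg$.

\begin{definition}[flow]
A locally Lipschitz function $u$ is a \emph{flow} in $\Omega$ if $|Du|\le1$ a.e. and
\begin{equation}\label{weak}
\int_\Omega\rho(|Du|^2)Du\cdot D\varphi\,dx=0\qquad\text{for all }\varphi\in C_c^\infty(\Omega).
\end{equation}
\end{definition}

The class of flows is invariant under rigid motions and under $u\mapsto u(r\,\cdot)/r$. We use this without further comment. A flow is not assumed to be a limit of subsonic flows.

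\begin{theorem}\label{thm1}
Let $n\ge2$ and let $u$ be a flow in $\Omega$.
\begin{itemize}
\item[(i)] There are universal $\alpha\in(0,1)$ and $C$ such that $u\in C^{1,\alpha}_{\rm loc}(\Omega)$ and
$$
|Du(x)-Du(x_0)|\le C\Big(\frac{|x-x_0|}{r}\Big)^{\alpha}\qquad\text{whenever }x\in B_r(x_0)\subset\Omega .
$$
\item[(ii)] The function $u$ is smooth outside the sonic set $\mathcal S:=\{|Du|=1\}$. If $x_0\in\mathcal S$ and $e=Du(x_0)$, then $Du=e$ on the whole component of $\Omega\cap(x_0+e^\perp)$ that contains $x_0$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm2}
Let $2\le n\le4$, let $u$ be a flow in $\Omega$, and put $d(x)=\operatorname{dist}(x,\partial\Omega)$. Then $u\in C^{2,1}_{\rm loc}(\Omega)$, and
$$
|D^2u|\le C\,\frac{\sqrt{1-|Du|^2}}{d}\quad\text{in }\Omega,\qquad |D^3u|\le\frac{C}{d^2}\quad\text{a.e. in }\Omega .
$$
\end{theorem}

For every polytropic gas there is a flow that is not $C^3$; see Remark \ref{rem:sharp}. For flows past a body we obtain the following.

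\begin{corollary}\label{cor:body}
Let $\Omega$ be an exterior domain with smooth compact boundary. Suppose that $\Omega$ is simply connected if $n\ge3$, and that $\partial\Omega$ is a single closed curve if $n=2$. Let $u$ be a flow in $\Omega$ with the slip condition, that is, let \eqref{weak} hold for all $\varphi\in C_c^\infty(\R^n)$. Assume that
\begin{equation}\label{far}
\lim_{R\to\infty}R^{-n}\int_{\Omega\cap B_R}|Du-v_\infty|\,dx=0\qquad\text{for some }|v_\infty|<1 .
\end{equation}
Then $|Du|<1$ everywhere in $\Omega$, and $u\in C^\infty(\Omega)$.
\end{corollary}

\begin{remark}
The two theorems are local, so they also apply to velocity fields with circulation. In a nozzle, Theorem \ref{thm1} says that interior sonic points occur only on flat cross-sections that carry the largest mass flux their area allows. We do not treat regularity up to the wall, and we do not know whether Theorem \ref{thm2} holds for $n\ge5$.
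\end{remark}

\section{Lower regularity for flows}\label{sec3}

Put $\mathcal A(\xi)=\rho(|\xi|^2)\xi$ and $a(\xi)=D\mathcal A(\xi)$. For a flow $u$ and a unit vector $e$ we write
$$
q=|Du|,\quad \nu=\frac{Du}{q},\quad V=\mathcal A(Du),\quad w=1-q^2,\quad z=z_e=1-Du\cdot e .
$$
Then
\begin{equation}\label{zw}
2z=w+|Du-e|^2 .
\end{equation}
We take coordinates $x=(x_1,x')$ with $e=e_1$. We write $D'$ for the gradient in $x'$ and $u_b=Du\cdot b$ for $b\in\R^n$. For $0<h\le1$, the intrinsic cylinders and their central discs are
$$
Q_r^h=\{|x_1|<\sqrt h\,r,\ |x'|<r\},\qquad Q_r=Q_r^1,\qquad B'_r=\{x_1=0,\ |x'|<r\}.
$$
For a flow in $Q^h_r$, the \emph{rescaled velocity at level $h$} is
\begin{equation}\label{U}
U(y)=(U_1,U')(y)=\Big(\frac{z}{h},\frac{D'u}{\sqrt h}\Big)(\sqrt h\,y_1,y'),\qquad y\in Q_r .
\end{equation}
It satisfies
\begin{equation}\label{wU}
w/h=2U_1-hU_1^2-|U'|^2,\qquad\text{and in particular}\quad |U'|^2\le2U_1 .
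\end{equation}

The symmetric matrix $a(\xi)$ has the eigenvalue $m'(|\xi|)$ in the direction $\xi$ and the eigenvalue $\rho(|\xi|^2)$ on $\xi^\perp$. By \eqref{hyp},
\begin{equation}\label{ell}
a(\xi)\zeta\cdot\zeta\simeq|\zeta|^2-(\xi\cdot\zeta)^2\qquad\text{for }|\xi|\le1,\ \zeta\in\R^n .
\end{equation}
It follows that, for $L\ge1$ and $0<s\le1$,
\begin{align}
a(Du)\zeta\cdot\zeta&\le C_L\,(h\zeta_1^2+|\zeta'|^2)&&\text{where }z\le Lh,\label{up}\\
a(Du)\zeta\cdot\zeta&\ge c_L\,s\,(h\zeta_1^2+|\zeta'|^2)&&\text{where }z\le Lh\text{ and }w\ge sh.\label{low}
\end{align}
Indeed, the form $|\zeta|^2-(Du\cdot\zeta)^2$ is nonnegative, is at most $|\zeta|^2$, and is at most $2z$ for $\zeta=e$. This gives \eqref{up}. The same form dominates both $w|\zeta|^2$ and $|\zeta-(Du\cdot\zeta)Du|^2$. Together with $|D'u|^2\le2z$, this gives \eqref{low}. Note that $h(\partial_1f)^2+|D'f|^2=|D_yf|^2$ in the variables of \eqref{U}.

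We do not know at the outset that $Du$ is weakly differentiable, so we use the field
$$
W=\mathcal W(Du),\qquad\mathcal W(\xi)=\frac{\xi}{|\xi|}\int_0^{|\xi|}\sqrt{1-t^2}\,dt .
$$
The map $\mathcal W$ is a $C^1$ homeomorphism between closed balls and a smooth diffeomorphism between their interiors. Moreover,
\begin{equation}\label{DW}
|D\mathcal W(\xi)\zeta|^2\simeq a(\xi)\zeta\cdot\zeta .
\end{equation}
Let $\Pi_\sigma$ be the nearest point projection onto $\overline B_{1-\sigma}$, $0<\sigma<1$. Comparing the derivatives of these radial maps, one sees that $V$ and $\Pi_\sigma(Du)$ are Lipschitz functions of $W$. The next two lemmas are proved in Section \ref{sec6}.

\begin{lemma}[Sobolev regularity]\label{lem:sob}
Let $u$ be a flow in $\Omega$, $b\in\R^n$ and $k\in\R$.
\begin{itemize}
\item[(i)] We have $W,V\in H^1_{\rm loc}(\Omega)$, and for every $\eta\in C_c^\infty(\Omega)$,
$$
\int_{\{u_b>k\}}\eta^2|\partial_bW|^2\,dx\le C\int(u_b-k)_+^2\,a(Du)D\eta\cdot D\eta\,dx .
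$$
\item[(ii)] At a.e. point of $\{q<1\}$, the approximate derivative $S$ of $Du$ exists and is symmetric.
\item[(iii)] If $q\le1-\sigma<1$ a.e. on $\{u_b>k\}$, then $v=(u_b-k)_+$ belongs to $H^1_{\rm loc}(\Omega)$ and $\dive(a(Du)Dv)\ge0$ weakly.
\end{itemize}
\end{lemma}

In (iii) the coefficients may be changed freely on $\{v=0\}$. Hence the De Giorgi-Nash-Moser theory \cite[Chapter 8]{GT} applies to $v$, with the ellipticity constants that hold on $\{v>0\}$. By (i), $W$ has a trace on every hyperplane, and we define $Du$ there as $\mathcal W^{-1}$ of this trace.

For $0<s\le\frac12$, let $U^s$ be defined by \eqref{U} with $\Pi_{sh}(Du)$ in place of $Du$. Then $U^s\in H^1_{\rm loc}$ and $|U^s-U|\le s$. We consider affine functions $\ell(U)=\beta\cdot U+\beta_0$ such that, for some $L\geq1$,
\begin{equation}\label{adm}
|\beta|=1,\qquad|\beta_0|\le L,\qquad|U|\le L\big(1+\ell(U)_-\big)\quad\text{a.e. in }Q_1 .
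\end{equation}
This covers two situations. If $z/h$ is bounded, then $U$ is bounded and $\beta$ may be any unit vector. If $\ell(U)=1-U_1$, then by \eqref{wU} condition \eqref{adm} holds with $L=3$ for \emph{every} flow.

\begin{lemma}[Intrinsic energy estimate]\label{lem:energy}
Let $u$ be a flow in $Q_1^h$ and assume \eqref{adm}. For $k\ge0$, $0<s\le\frac12$ and $\eta\in C_c^\infty(Q_1)$,
$$
\int_{\{\ell(U)>k+s\}}\eta^2|DU^s|^2\,dy\le C_Ls^{-3}\int_{\{\ell(U)>k\}}|D\eta|^2\,dy .
$$
\end{lemma}

The constant does not depend on $h$, and the same is therefore true in the following consequence.

\begin{lemma}[From measure to pointwise bounds]\label{lem:DG}
For $L\ge1$ and $\delta\in(0,1)$ there is $\varepsilon_0=\varepsilon_0(n,\rho,L,\delta)>0$ with the following property. If $u$ is a flow in $Q_1^h$, \eqref{adm} holds, and $|\{\ell(U)>0\}\cap Q_1|\le\varepsilon_0$, then $\ell(U)\le\delta$ a.e. in $Q_{1/2}$.
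\end{lemma}

\begin{proof}
Set $k_j=\delta(1-2^{-j})$, $r_j=\frac12+2^{-j-1}$ and $Y_j=|\{\ell(U)>k_j\}\cap Q_{r_j}|$. Fix $j$, and let
$$
s=\tfrac14(k_{j+1}-k_j),\qquad f=(\ell(U^s)-k_j-2s)_+ .
$$
Then $f\le2L$, $f=0$ where $\ell(U)\le k_j+s$, and $f\ge s$ where $\ell(U)>k_{j+1}$. Take a cutoff $\eta\in C_c^\infty(Q_{r_j})$ with $\eta=1$ on $Q_{r_{j+1}}$ and $|D\eta|\le C2^j$. The Sobolev and Cauchy-Schwarz inequalities and Lemma \ref{lem:energy} give
$$
s\,Y_{j+1}^{\frac{n-1}n}\le C\int|D(\eta f)|\,dy\le C_L2^js^{-3/2}\,Y_j .
$$
Hence $Y_{j+1}\le C_{L,\delta}^{\,j+1}\,Y_j^{n/(n-1)}$, and $Y_j\to0$ if $Y_0$ is small enough.
\end{proof}

\begin{corollary}[Compactness]\label{cor:comp}
Let $u_j$ be flows in $Q_1^{h_j}$ with $z_j\le Lh_j$. Then a subsequence of the rescaled velocities $U^{(j)}$ converges in $L^1(Q_1)$ to some $U^{(\infty)}$. If $\beta$ is a unit vector and $\beta\cdot U^{(\infty)}$ is continuous, then $\beta\cdot U^{(j)}$ converges in $L^\infty_{\rm loc}(Q_1)$ along this subsequence.
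\end{corollary}

\begin{proof}
Lemma \ref{lem:energy} with $\ell(U)=1+U_1$ and $k=0$ bounds $(U^{(j)})^s$ in $H^1_{\rm loc}$ for each $s$. Since $|U^s-U|\le s$ and $U^{(j)}$ is bounded, the first claim follows.

Given $y_0\in Q_1$ and $\delta\in(0,1)$, choose $r$ so that $\beta\cdot U^{(\infty)}$ oscillates by less than $\delta$ in $y_0+Q_r\subset Q_1$. For large $j$, Lemma \ref{lem:DG} applies in this cylinder to $\ell(U)=\pm\beta\cdot(U-U^{(\infty)}(y_0))-2\delta$. It yields $|\beta\cdot(U^{(j)}-U^{(\infty)})|\le4\delta$ a.e. in $y_0+Q_{r/2}$.
\end{proof}

\section{H\"older estimates on the velocity}\label{sec4}

We first prove the improvement of $Du\cdot e$ and use it to describe the sonic set. We then run the dichotomy in intrinsic cylinders.

\subsection{Improvement of $Du\cdot e$ and the sonic set}

\begin{lemma}\label{lem:improve}
For every $\mu>0$ there is $\delta=\delta(n,\rho,\mu)\in(0,1)$ with the following property. If $u$ is a flow in $Q_2^h$ and
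$$
\mathcal H^{n-1}\big(\{Du\cdot e\le1-h\}\cap B'_1\big)\ge\mu,
$$
then $Du\cdot e\le1-\delta h$ a.e. in $Q_{1/2}^{\delta h}$.
\end{lemma}

\begin{proof}
Let $\ell(U)=1-U_1$. For $i\ge0$ put $h_i=4^{-i}h$ and
$$
f_i=\min\big\{1,\big(4\ell(U^{1/8})-1\big)_+\big\},
$$
where $U$ is the rescaled velocity at level $h_i$. Then $f_i=0$ where $z\ge\frac78h_i$, and $f_i=1$ where $z\le h_{i+1}$. This also holds for the traces on $B_1'$, since $f_i$ is a Lipschitz function of $W$. Lemma \ref{lem:energy} with $k=0$ and $s=\frac18$ gives $\|f_i\|_{H^1(Q_1)}\le C_0$ with $C_0$ universal.

The sets $\{0<f_i<1\}\cap B_1'$ are disjoint. So for every $N$ there is $i<N$ such that $f=f_i$ satisfies
\begin{equation}\label{gap}
\mathcal H^{n-1}(\{0<f<1\}\cap B_1')\le\frac CN,\qquad\mathcal H^{n-1}(\{f=0\}\cap B_1')\ge\mu .
\end{equation}
Given $\sigma>0$, we claim that $\int_{B_1'}f\le\sigma$ if $N=N(n,C_0,\mu,\sigma)$ is large. Otherwise there are functions $0\le f\le1$, bounded by $C_0$ in $H^1(Q_1)$, that satisfy \eqref{gap} with $N\to\infty$ and have $\int_{B_1'}f>\sigma$. A subsequence of their traces converges in $L^2(B_1')$ to a nonconstant characteristic function in $H^{1/2}(B_1')$. This is impossible, because an integer-valued function in $H^{1/2}$ of a ball is constant \cite{Bre02}.

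By the claim and the $H^1$ bound, $\int_{|y'|<1}f(y_1,y')\,dy'\le\sigma+C|y_1|^{1/2}$. Let $0<\theta\le\frac12$, and let $\widetilde U$ be the rescaled velocity at level $\theta^2h_i$. Since $f=1$ where $z<\theta^2h_i$,
$$
|\{\ell(\widetilde U)>0\}\cap Q_1|\le\frac1\theta\int_{Q_1\cap\{|y_1|<\theta\}}f\,dy\le2\sigma+C\sqrt\theta .
$$
For universal choices of $\sigma$ and $\theta$, Lemma \ref{lem:DG} gives $z\ge\frac12\theta^2h_i$ a.e. in $Q_{1/2}^{\theta^2h_i}$. We take $\delta=\frac12\theta^24^{-N}$.
\end{proof}

\begin{proposition}\label{pro:sonic}
Every flow is of class $C^1$ and satisfies Theorem \ref{thm1}{\rm(ii)}. Moreover, $DW=0$ a.e. on $\mathcal S$.
\end{proposition}

\begin{proof}
Fix a point of $\Omega$, say the origin. Let $K_r$ be the closed convex hull of the essential range of $Du$ in $B_r$, and let $K=\bigcap_rK_r$.

\smallskip
\textbf{Step 1.} Suppose that $K$ contains a unit vector $e$. Then
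\begin{equation}\label{plane}
Du=e\quad\mathcal H^{n-1}\text{-a.e. on }e^\perp\cap B_r\text{ for small }r .
\end{equation}
Otherwise Lemma \ref{lem:improve} applies with some $h$ and $\mu$, and gives $K\subset\{\xi\cdot e\le1-\delta h\}$, which excludes $e$.

It follows that $K$ contains at most one unit vector. Two opposite ones are incompatible with \eqref{plane}. Two linearly independent ones would make $W$ take different constant values on two transversal hyperplanes. Then $\int|DW|^2\,d\mathcal H^1\ge c'/t$, with some $c'>0$, on almost every small circle of radius $t$ around their intersection. This contradicts $W\in H^1_{\rm loc}$.

\smallskip
\textbf{Step 2.} Suppose that $K$ is not a single point. It then has at least two exposed points, and one of them, $\xi_0$, satisfies $|\xi_0|<1$. Choose $b$ so that $\xi\mapsto b\cdot\xi$ attains its maximum $M$ over $K$ only at $\xi_0$. Put $M_r=\operatorname{ess\,sup}_{B_r}u_b$, so that $M_r\downarrow M$ as $r\downarrow0$.

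The sets $\{\xi\in K_r:b\cdot\xi\ge M-\sigma\}$ shrink to $\{\xi_0\}$ as $r,\sigma\to0$. For a small fixed $\sigma$, Lemma \ref{lem:sob}(iii) therefore shows that $(u_b-M+\sigma)_+$ is a subsolution of a uniformly elliptic equation near the origin. By the weak Harnack inequality,
$$
r^{-n}\int_{B_{r/2}}\min\{M_r-u_b,\sigma\}\,dx\le C'(M_r-M_{r/4})\to0\qquad\text{as }r\to0,
$$
with $C'$ independent of $r$. Hence $Du(r\,\cdot)\to\xi_0$ in measure on bounded sets. By Corollary \ref{cor:comp} with $h_j=1$, the convergence is uniform near the origin. Thus $K=\{\xi_0\}$, a contradiction.

So $K$ is a single point at every point of $\Omega$, which means that $Du$ is continuous. Outside $\mathcal S$ the equation is locally uniformly elliptic, and $u$ is smooth. By \eqref{plane}, the set $\{Du=e\}$ is relatively open in $\Omega\cap(x_0+e^\perp)$. It is also relatively closed, and Theorem \ref{thm1}(ii) follows.

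\smallskip
\textbf{Step 3.} Let $0\in\mathcal S$, $e=Du(0)$, $u(0)=0$ and $B_{3r}\subset\Omega$. Since $u=0$ and $u_1=1$ on $B_{3r}'$, we have $u(x_1,x')=x_1(1+o(1))$ as $x_1\to0$, uniformly for $|x'|<r$. Let $\bar x\in\mathcal S$ tend to $0$. Over $\{|x'|<r\}$, the sonic hyperplane through $\bar x$ is the graph of an affine function $\lambda$, which tends to zero uniformly. As $u=u(\bar x)$ on this graph, $\lambda=u(\bar x)(1+o(1))$ uniformly. Thus $|D'\lambda|=o(|\bar x|)$, and so $|Du(\bar x)-e|=o(|\bar x|)$. The approximate derivative of $W$ therefore vanishes at every density point of $\mathcal S$.
\end{proof}

\subsection{The dichotomy in intrinsic cylinders}

The iteration will stop when $w$ becomes comparable to the level $h$. The next lemma covers that case.

\begin{lemma}\label{lem:schauder}
Let $u$ be a flow in $Q_1^h$ with $z\le Lh$ and $w\ge h/L$. Then
$$
|D^2u|\le C_L\sqrt h\qquad\text{and}\qquad|D^3u|\le C_L\qquad\text{in }Q^h_{1/2}.
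$$
\end{lemma}

\begin{proof}
The flow is smooth, and each component of $U$ solves $\dive_y(\tilde aD_yU_k)=0$. Write $m'(q)=(1-q^2)\omega(q^2)$ with $\omega$ smooth. Then, for $i,j\ge2$,
$$
\tilde a_{11}=\omega\,\frac wh-2\rho'|U'|^2,\qquad\tilde a_{1j}=2\rho'(1-hU_1)U_j,\qquad\tilde a_{ij}=\rho\,\delta_{ij}+2h\rho'U_iU_j,
$$
where $\omega,\rho,\rho'$ are evaluated at $q^2=1-w$. By \eqref{wU}, these are smooth functions of $U$ with bounds independent of $h$. By \eqref{up} and \eqref{low}, $\tilde a$ is uniformly elliptic. The De Giorgi-Nash and Schauder estimates give $\|U\|_{C^2(Q_{1/2})}\le C_L$.

Derivatives of $u$ that involve $\partial_1$ are derivatives of $u_1=1-hU_1$, and each further differentiation costs at most a factor $h^{-1/2}$. The remaining ones are $x'$-derivatives of $\sqrt h\,U'$. This gives both bounds.
\end{proof}

\begin{proposition}[Intrinsic oscillation estimate]\label{pro:osc}
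For $L\ge1$ and $\varepsilon>0$ there is $\theta=\theta(n,\rho,L,\varepsilon)\in(0,1)$ such that every flow in $Q_1^h$ with $z\le Lh$ satisfies
$$
\osc_{Q_\theta^h}z+\osc_{Q_\theta^h}w\le\varepsilon h,\qquad\osc_{Q_\theta^h}Du\le\varepsilon\sqrt h .
$$
\end{proposition}

\begin{proof}
By \eqref{wU}, it is enough to make $\osc_{Q_\theta}U$ small. Suppose that there are $\varepsilon\in(0,1)$ and flows $u_j$ in $Q_1^{h_j}$ with $z_j\le Lh_j$ and $\osc_{Q_{1/j}}U^{(j)}>\varepsilon$. We may assume that $h_j\to h_\infty$ and $U^{(j)}\to U^{(\infty)}$ in $L^1$. If $h_\infty>0$, then $U^{(\infty)}$ is the rescaled velocity of a flow, and it is continuous by Proposition \ref{pro:sonic}. Corollary \ref{cor:comp} then gives a contradiction. So $h_j\to0$. We drop the index $j$ where possible.

\smallskip
\textbf{Step 1.} We first treat $U'$. The function $\phi_j(y)=h^{-1/2}(u(\sqrt hy_1,y')-u(0))-y_1$ has gradient $(-hU_1,U')$. Hence the limit of $U'$ has the form $D'\phi$ with $\phi=\phi(y')$. By \eqref{hyp}, $\rho(q^2)=1+\frac w2+O(w^2)$, so \eqref{zw} gives $V_1=1-\frac h2|U'|^2+O(h^2)$. The equation becomes
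$$
\partial_{y_1}\big(-\tfrac12|U'|^2+O(h)\big)+\dive_{y'}\big(U'+O(h)\big)=0 .
$$
The first term tends to $-\frac12\partial_{y_1}|D'\phi|^2=0$, so $\phi$ is harmonic. By Corollary \ref{cor:comp}, $U'\to D'\phi$ locally uniformly.

\smallskip
\textbf{Step 2.} Let $\sigma=\varepsilon/20$ and $v=U_1-\frac12|D'\phi(0)|^2$. By Step 1 and \eqref{wU}, there is $r_0>0$ such that, for all large $j$,
\begin{equation}\label{vw}
\osc_{Q_{r_0}}U'\le\sigma,\qquad\Big|\frac{w}{2h}-v\Big|\le\sigma\quad\text{in }Q_{r_0}.
\end{equation}
In particular, $-\sigma\le v\le L$ there. Let $r\le r_0$, and suppose that $M:=\sup_{Q_r}v\ge8\sigma$. Let $\varepsilon_0$ be given by Lemma \ref{lem:DG} for $\ell(U)=\frac M2-v$ and $\delta=2\sigma$. It can be chosen to depend only on $n,\rho,L,\sigma$.

\emph{Case 1.} $|\{v<M/2\}\cap Q_r|\le\varepsilon_0r^n$. Then $v\ge2\sigma$, and so $w\ge2\sigma h$, in $Q_{r/2}$. By Lemma \ref{lem:schauder}, $|D_yU|\le C_{L,\sigma}/r$ in $Q_{r/4}$; this is the bound obtained in its proof. Hence $\osc_{Q_{\tau r}}v\le\sigma$ for some $\tau=\tau(n,\rho,L,\sigma)>0$.

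\emph{Case 2.} $|\{v<M/2\}\cap Q_r|>\varepsilon_0r^n$. On $\{v>M/2\}$ we have $w\ge6\sigma h$. By Lemma \ref{lem:sob}(iii), \eqref{up} and \eqref{low}, the function $(v-M/2)_+$ is a subsolution of a uniformly elliptic equation in $y$. It vanishes on a fixed portion of $Q_r$. The weak Harnack inequality gives $\sup_{Q_{r/2}}v\le(1-\delta_0)M$ with $\delta_0=\delta_0(n,\rho,L,\sigma)>0$.

Apply this for $r=r_0,r_0/2,r_0/4,\dots$. After a number of steps bounded independently of $j$, either Case 1 occurs or $M<8\sigma$. In both events $\osc_{Q_{r_1}}v\le9\sigma$, with $r_1>0$ independent of $j$. By \eqref{vw}, $\osc_{Q_{r_1}}U\le10\sigma<\varepsilon$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Only (i) remains, and we may take $B_r(x_0)=B_1$. Let $\theta$ be given by Proposition \ref{pro:osc} for $L=2$ and $\varepsilon=\frac1{100}$. Put
$$
\tau=\theta/7,\qquad h_k=4^{-k},\qquad r_k=\tau^k/2 .
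$$
We write $Q_r^h(e)$ to show the axis of a cylinder. We look for unit vectors $e^k$ with
\begin{equation}\label{ind}
z_{e^k}\le2h_k\quad\text{in }Q^{h_k}_{r_k}(e^k)\subset B_1 .
\end{equation}
For $k=0$ any unit vector works.

Assume \eqref{ind} and $w(0)<h_k/20$, and let $e^{k+1}=\nu(0)$. Then $|e^{k+1}-Du(0)|\le h_k/20$ and $|e^{k+1}-e^k|\le3\sqrt{h_k}$. The last bound gives $Q^{h_{k+1}}_{r_{k+1}}(e^{k+1})\subset Q^{h_k}_{\theta r_k}(e^k)$. In this set, Proposition \ref{pro:osc} yields
$$
2z_{e^{k+1}}=w+|Du-e^{k+1}|^2\le\tfrac{3}{50}h_k+\big(\tfrac3{50}\big)^2h_k\le4h_{k+1}.
$$
So \eqref{ind} holds for $k+1$.

Let $R_k=\sqrt{h_k}\,r_k$, and define $\alpha$ by $(\tau/2)^\alpha=\frac12$. As long as \eqref{ind} holds, \eqref{zw} gives
\begin{equation}\label{dec}
|Du-Du(0)|\le4\sqrt{h_k}\le CR_k^\alpha\quad\text{in }B_{R_k}.
\end{equation}
If the construction never stops, this proves (i). Otherwise $w(0)\ge h_k/20$ at some step, and $w\ge h_k/25$ in $Q^{h_k}_{\theta r_k}(e^k)$. Lemma \ref{lem:schauder} gives
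$$
|Du(x)-Du(0)|\le C\frac{\sqrt{h_k}}{r_k}|x|\le CR_k^{\alpha-1}|x|\le C|x|^\alpha\qquad\text{for }|x|<\tfrac12\theta R_k .
$$
Larger values of $|x|$ are covered by \eqref{dec} for the indices $0,\dots,k$ and by $|Du|\le1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:body}]
Theorem \ref{thm1}(i) in the balls $B_{|x|/2}(x)$ and \eqref{far} show that $Du(x)\to v_\infty$ as $|x|\to\infty$. So $\mathcal S$ is bounded. If $\mathcal S\ne\emptyset$, then by Theorem \ref{thm1}(ii) it contains a bounded component $P$ of a hyperplane section of $\Omega$, and $u$ equals a constant $u_0$ on $P$.

The relatively closed hypersurface $P$ disconnects $\Omega$. For $n\ge3$ this holds because $\Omega$ is simply connected, and for $n=2$ because $P$ is a cross-cut. Only one component of $\Omega\setminus P$ is unbounded, so there is a bounded component $E$. The function $(u-u_0)\mathbf 1_E$ lies in $H^1(\Omega)$ and has bounded support. By density it is admissible in \eqref{weak}, whence $\int_E\rho|Du|^2=0$. This contradicts $|Du|=1$ on the nonempty set $\partial E\cap\Omega\subset P$.
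\end{proof}

\section{Optimal estimates in low dimensions}\label{sec5}

By Theorem \ref{thm1}, it suffices to study flows with
\begin{equation}\label{near}
|Du-e|\le\tfrac1{10}.
\end{equation}
Let $u$ be such a flow in $Q_3$, with $u(0)=0$. For $|t|\le1$, the level set $\Sigma_t=\{u=t\}$ is a $C^1$ graph $x_1=\Phi(t,x')$ over $\{|x'|<3\}$, and
\begin{equation}\label{graph}
|\Phi(t,x')|\le\tfrac{10}9\big(|t|+|u(0,x')|\big)<2 .
\end{equation}
Let $\Sigma_t'=\Sigma_t\cap\{|x'|<1\}$. The normal $\nu$ belongs to $H^1_{\rm loc}$, and we write $A=D\nu\,(I-\nu\otimes\nu)$ for the second fundamental form of the level sets. The following estimate holds in every dimension and is proved in Section \ref{sec7}.

\begin{proposition}[Estimates on level sets]\label{pro:level}
Let $u$ be a flow in $Q_3$ with \eqref{near} and $u(0)=0$. If $0<h\le\frac1{100}$ and $w\le h$ on $\Sigma_0$, then
$$
\sup_{|t|\le3\sqrt h}\int_{\Sigma_t'}w^2\,d\mathcal H^{n-1}\le Ch^2,\qquad
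\int_{-3\sqrt h}^{3\sqrt h}\int_{\Sigma_t'}|A|^2\,d\mathcal H^{n-1}dt\le Ch^{3/2}.
$$
\end{proposition}

In the rest of this section $n\le4$. The restriction enters only through the next lemma. For $x\in\overline{Q_1^h}$ we put
$$
\delta(x)=1-\max\{|x_1|/\sqrt h,\,|x'|\}.
$$

\begin{lemma}\label{lem:sup}
Let $u$ be a flow in $Q_3$ with \eqref{near} and $u(0)=0$, and let $0<h\le1$. If $w\le h$ on $\Sigma_0$ and $|u|\le\sqrt h$ on $B_3'$, then $z\le Ch$ in $Q^h_{1/2}$.
\end{lemma}

\begin{proof}
We may assume $h\le\frac1{100}$. The slope $T=D'\Phi=-\nu'/\nu_1$ is a Sobolev function of $(t,x')$, and $|D'T|\le C|A|$ a.e. For $|t|\le3\sqrt h$, \eqref{graph} gives $|\Phi|\le5\sqrt h$. By the divergence theorem, the mean of $T(t,\cdot)$ over $\{|x'|<1\}$ is then $O(\sqrt h)$. Since $n-1\le3$, the Sobolev-Poincar\'e inequality and Proposition \ref{pro:level} give
\begin{equation}\label{T}
\int_{-3\sqrt h}^{3\sqrt h}\|T(t,\cdot)\|^2_{L^6(|x'|<1)}\,dt\le Ch^{3/2}.
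\end{equation}

Let $\bar x$ maximize $\delta(x)^{10}z(x)$ on $\overline{Q_1^h}$, and write $M=z(\bar x)$, $\delta=\delta(\bar x)$. We must show that $\delta^{10}M\le Ch$, so we may assume $\delta^{10}M\ge h$. Put $r=\frac\delta2\sqrt{h/M}\le\frac\delta2$. In $\bar x+Q_r^M$ we have $\delta(x)\ge\delta/2$, and hence $z\le2^{10}M$. By Proposition \ref{pro:osc}, $z\ge M/2$ in $\bar x+Q^M_{\theta r}$, with $\theta$ universal.

In this cylinder $|u|\le2\sqrt h$, $|D'u|\le C\sqrt M$ and $u_1\ge\frac9{10}$. It therefore contains the part of $\Sigma_t$ over $\{|x'-\bar x'|<cr\}$, for all $t$ in a subinterval of $[-2\sqrt h,2\sqrt h]$ of length $2c\sqrt Mr=c\delta\sqrt h$. On these parts,
$$
M/2\le z\le1-u_1^2\le w+|T|^2 .
$$
We average in $x'$ and $t$. By H\"older's inequality, Proposition \ref{pro:level} and \eqref{T},
$$
M\le Ch\big(r^{-\frac{n-1}2}+\delta^{-1}r^{-\frac{n-1}3}\big)\le Ch\,\delta^{-1}r^{-3/2}\le Ch\,\delta^{-5/2}(M/h)^{3/4}.
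$$
This is the same as $\delta^{10}M\le Ch$.
\end{proof}

We now transfer the hypothesis from the level set to the hyperplane, where Lemma \ref{lem:improve} is available.

\begin{lemma}\label{lem:flat}
Let $u$ be a flow in $Q_3$ with \eqref{near}, and let $0<h\le1$. If $z\le h$ on $B_1'$, then $z\le Ch$ in $Q_{1/2}^h$.
\end{lemma}

\begin{proof}
Let $\bar x$ maximize $\delta(x)^2z(x)$ on $\overline{Q_1^h}$, and write $M=z(\bar x)\le\frac1{10}$, $\delta=\delta(\bar x)$. We may assume $\delta^2M>2h$. By maximality, $z\le4M$ in $Q^h_{1-\delta/2}$.

Put $\hat x=(0,\bar x')$ and $r=\delta/20$. Since $|D'u|\le\sqrt{2h}$ on $B_1'$,
$$
|u-u(\hat x)|\le3r\sqrt{2h}\le r\sqrt{9M}\quad\text{on }\hat x+B_{3r}' .
$$
By \eqref{graph}, the level set through $\hat x$ in $\hat x+Q_{3r}$ lies in $\{|x_1|\le5r\sqrt h\}$. It is thus contained in $Q^h_{1-\delta/2}$, and $w\le2z\le9M$ on it. Lemma \ref{lem:sup}, at scale $r$ and level $9M$, gives $z\le CM$ in $\hat x+Q^M_{r/2}$. By Proposition \ref{pro:osc}, there is a universal $\theta$ such that
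$$
z\le z(\hat x)+M/2\le h+M/2<M\quad\text{in }\hat x+Q^M_{\theta\delta}.
$$
This cylinder cannot contain $\bar x$. Hence $\theta\delta\sqrt M\le|\bar x_1|\le\sqrt h$, that is, $\delta^2M\le Ch$.
\end{proof}

\begin{proposition}[Harnack inequality]\label{pro:harnack}
Every flow in $Q_{10}$ with \eqref{near} satisfies
$$
\sup_{B'_{1/2}}z\le Cz(0).
$$
\end{proposition}

\begin{proof}
Let $\bar x\in B_1'$ and $0<r\le1$, and suppose that $z\ge k>0$ on $\bar x+B_r'$. Lemma \ref{lem:improve} at scale $4r$ gives $z\ge2^{-\kappa}k$ on $\bar x+B_{2r}'$, with $\kappa>0$ universal. We repeat this until the radius exceeds $1$ and obtain
\begin{equation}\label{exp}
z(0)\ge(r/2)^\kappa k .
\end{equation}

Now let $\bar x$ maximize $(1-|x'|)^\kappa z$ on $\overline{B_1'}$. Write $M=z(\bar x)$ and $\delta=1-|\bar x'|$; we may assume that both are positive. Then $z\le\min\{1,2^\kappa M\}$ on $\bar x+B'_{\delta/2}$. Lemma \ref{lem:flat} gives $z\le CM$ in $\bar x+Q^M_{\delta/4}$, and Proposition \ref{pro:osc} gives $z\ge M/2$ on $\bar x+B'_{c\delta}$. By \eqref{exp}, $\delta^\kappa M\le Cz(0)$.
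\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We first prove the two estimates at a point outside $\mathcal S$. We may assume that $u$ is a flow in $B_1$ and that this point is the origin. If $w(0)\ge\frac1{20}$, then $w\ge\frac1{40}$ in a ball of universal radius by Theorem \ref{thm1}, and Lemma \ref{lem:schauder} applies with $h=1$.

If $0<w(0)<\frac1{20}$, take $e=\nu(0)$ and $h=z(0)=1-q(0)$, so that $h\le w(0)\le2h$. By Theorem \ref{thm1}, after a universal dilation \eqref{near} holds in $Q_{10}$. Proposition \ref{pro:harnack} and Lemma \ref{lem:flat} give $z\le Ch$ in $Q^h_{1/4}$. By Proposition \ref{pro:osc}, $w\ge h/2$ in $Q^h_c$. Lemma \ref{lem:schauder} now yields $|D^2u(0)|\le C\sqrt{w(0)}$ and $|D^3u(0)|\le C$.

Define $B=D^2u$ outside $\mathcal S$ and $B=0$ on $\mathcal S$. By the first estimate, $B$ is continuous. By the second, it is locally Lipschitz. The derivative of $\Pi_\sigma(Du)\in H^1_{\rm loc}$ vanishes a.e. on $\mathcal S$ by Proposition \ref{pro:sonic}. Elsewhere it is bounded by $|B|$, and it equals $B$ on $\{q<1-\sigma\}$. Letting $\sigma\to0$, we find that $D^2u=B$ in the sense of distributions in $\Omega$.
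\end{proof}

\begin{remark}[Optimality]\label{rem:sharp}
Let $\rho$ be as in \eqref{poly} and $n=2$; for $n>2$ add dummy variables. The line $\{x_2=0\}$ is noncharacteristic at the origin for the data
$$
u(x_1,0)=x_1-x_1^3,\qquad u_2(x_1,0)=0 .
$$
The Cauchy-Kovalevskaya theorem gives an analytic solution near the origin. By uniqueness it is odd in $x_1$, so $u=g(x_2)x_1+k(x_2)x_1^3+O(x_1^5)$. The coefficient of $x_1$ in the equation is
$$
(\rho(g^2)g')'+2\rho'(g^2)gg'^2+6k\,m'(g)=0,\qquad g(0)=1,\quad g'(0)=0 .
$$
Since $m'(1)=0$, uniqueness for this ordinary differential equation gives $g\equiv1$. As $k(0)=-1$, we get $|Du|^2=1+6kx_1^2+O(x_1^4)\le1$ near the origin. Now replace $u$ by $x_1$ in $\{x_1>0\}$. The result is a $C^2$ flow in which $u_{111}$ jumps across the sonic line. For this flow $|D^2u|$ is comparable to $\sqrt w$, so the first estimate of Theorem \ref{thm2} is sharp as well.
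\end{remark}

\section{Proof of the energy estimates}\label{sec6}

\begin{proof}[Proof of Lemma \ref{lem:sob}]
(i) Write $\Delta_tf=(f(\cdot+tb)-f)/t$. Then $\dive(a_tD\Delta_tu)=0$, where $a_t(x)$ is the mean of $a$ over the segment from $Du(x)$ to $Du(x+tb)$. We test with $\eta^2(\Delta_tu-k)_+$ and use the Cauchy-Schwarz inequality for $a_t$:
$$
\int_{\{\Delta_tu>k\}}\eta^2a_tD\Delta_tu\cdot D\Delta_tu\,dx\le4\int(\Delta_tu-k)_+^2\,a_tD\eta\cdot D\eta\,dx .
$$
By \eqref{DW} and Jensen's inequality, $|\Delta_tW|^2\le Ca_tD\Delta_tu\cdot D\Delta_tu$. The choice $k<-|b|$ shows that $W$, and hence $V$, lies in $H^1_{\rm loc}$. Along a sequence $t\to0$, the quantities $\Delta_tW$, $\Delta_tu$, $a_t$ converge a.e. to $\partial_bW$, $u_b$, $a(Du)$. Fatou's lemma and dominated convergence give the inequality.

(ii) At a.e. $x$, the function $W$ is differentiable in the $L^2$ sense \cite[Section 6.1]{EG}. If also $q(x)<1$, then $\mathcal W^{-1}$ is bounded and is smooth near $W(x)$, so its first order Taylor remainder at $W(x)$ is globally quadratic. Hence $(Du(x+ry)-Du(x))/r\to Sy$ in $L^1_{\rm loc}$ as $r\to0$, where $DW=D\mathcal W(Du)S$. The limit is curl free, so $S$ is symmetric.

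(iii) We can write $v=(u_b-k)_+\chi(q)$, where $\chi$ is smooth, equals $1$ on $[0,1-\sigma]$ and vanishes near $1$. So $v$ is a Lipschitz function of $W$. By (ii), $\partial_bV=a(Du)Sb=a(Du)Dv$ a.e. on $\{v>0\}$. Test $\dive\partial_bV=0$ with $\varphi\min\{1,v/\varepsilon\}$, where $\varphi\ge0$. This gives
$$
\int\min\{1,v/\varepsilon\}\,a(Du)Dv\cdot D\varphi\,dx\le0,
$$
and we let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:energy}]
Put $\tau=s/(4L)$, $\ell_0=\ell$, and $\ell_j(U)=\ell(U)+\tau U_j$ for $j=1,\dots,n$. By \eqref{adm}, $|\ell_j(U)-\ell(U)|\le\frac s4(1+\ell(U)_-)$. Therefore
$$
\{\ell(U)>k+s\}\subset\{\ell_j(U)>k+\tfrac s2\}\subset\{\ell(U)>k\}.
$$
On the last set $|U|\le L$. There $\ell_j(U)\le C_L$ and $z\le Lh$, and \eqref{up} gives $a(Du)D_x\eta\cdot D_x\eta\le C_L|D_y\eta|^2$.

Up to an additive constant, $\ell_j(U)=u_{b_j}$ for vectors $b_j$ with
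$$
b_1-b_0=-\frac{\tau}{h}e_1,\qquad b_j-b_0=\frac{\tau}{\sqrt h}e_j\quad(j\ge2).
$$
We apply Lemma \ref{lem:sob}(i) to each $b_j$ and subtract the directional derivatives. This gives
\begin{equation}\label{E}
\int_{\{\ell(U)>k+s\}}\eta^2\mathcal E\,dy\le C_Ls^{-2}\int_{\{\ell(U)>k\}}|D_y\eta|^2\,dy,
\end{equation}
where $\mathcal E=h^{-2}|\partial_{x_1}W|^2+h^{-1}|D'W|^2$. It remains to show that $|D_yU^s|^2\le C_Ls^{-1}\mathcal E$ a.e. on $\{z\le Lh\}$.

\emph{Case 1.} $q<1-sh$. Here $U^s=U$ and $w\ge sh$. By the symmetry of $S$, the approximate gradient of $u_j$ is $Se_j$. So \eqref{low} and \eqref{DW} give
$$
|D_yu_j|^2\le C_Ls^{-1}a(Du)Se_j\cdot Se_j\le C_Ls^{-1}|\partial_{x_j}W|^2 .
$$
We divide by $h^2$ for $j=1$ and by $h$ for $j\ge2$, and sum.

\emph{Case 2.} $q\ge1-sh\geq\frac12$. Here $\Pi_{sh}(Du)=(1-sh)\nu$ with $\nu=W/|W|$, and
$$
|D_y\nu|^2\le C|D_xW|^2\le Ch\,\mathcal E .
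$$
Since $\nu\cdot\partial_{y_i}\nu=0$ and $|\nu-e|^2\le C_Lh$, we also have $|D_y\nu_1|^2\le C_Lh|D_y\nu|^2$. Hence $|D_yU^s|^2\le C_L\mathcal E$.

Together with \eqref{E}, the two cases prove the lemma.
\end{proof}

\section{The proof of Proposition \ref{pro:level}}\label{sec7}

Let $\psi(x')$ be a smooth cutoff with $0\le\psi\le1$, equal to $1$ on $\{|x'|\le1\}$ and supported in $\{|x'|<2\}$. Put $\eta=\psi^4$ and $\partial_\nu=\nu\cdot D$. By \eqref{near}, $q\in[\frac9{10},1]$. For $i=0,1$ define
$$
G_i(q)=\int_q^1s^i\,\frac{m'(s)}{m(s)}\,ds\simeq w^2 .
$$
The functions $\nu$, $m=m(q)$ and $G_i=G_i(q)$ are Lipschitz functions of $W$. They lie in $H^1_{\rm loc}$, and their derivatives vanish a.e. on $\mathcal S$ by Proposition \ref{pro:sonic}. For $|t|<1$ set
$$
I(t)=\int_{\Sigma_t}G_1m\,\eta,\qquad R(t)=\int_{\Sigma_t}(G_1+qG_0)\frac mq\,\partial_\nu\eta,\qquad J(t)=\int_{\Sigma_t}|A|^2\eta .
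$$
The functions $I$ and $R$ are continuous, and $I\simeq\int_{\Sigma_t}w^2\psi^4\le C$. Since $w^2\psi^3\le(w^2\psi^4)^{3/4}$, H\"older's inequality gives
\begin{equation}\label{R}
|R|\le CI^{3/4}.
\end{equation}

\begin{lemma}\label{lem:ode}
In the sense of distributions on $(-1,1)$,
\begin{equation}\label{ode}
(I'-R)'+cJ\le C\sqrt I .
\end{equation}
\end{lemma}

\begin{proof}
Let $0\le\chi\in C_c^\infty(-1,1)$; below, $\chi$ and its derivatives are evaluated at $u$. We test $\dive\partial_kV=0$ with $\nu_k\chi\eta$ and sum over $k$. Outside $\mathcal S$ the flow is smooth, $V=m\nu$, and the component of $Dq$ orthogonal to $\nu$ equals $q\,\partial_\nu\nu$. Hence
$$
\partial_kV_i\,\partial_i\nu_k=m|A|^2+qm'|\partial_\nu\nu|^2\ge m|A|^2,\qquad\nu_k\partial_kV=(\partial_\nu m)\nu+m\,\partial_\nu\nu .
$$
On $\mathcal S$ all these terms vanish a.e. We obtain
\begin{equation}\label{id1}
\int\chi\eta\,m|A|^2+\int\partial_\nu m\,(q\chi'\eta+\chi\,\partial_\nu\eta)+\int\chi m\,\partial_\nu\nu\cdot D\eta\le0 .
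\end{equation}
Since $q^i\partial_\nu m=-V\cdot DG_i$ and $\dive V=0$, the second integral equals
\begin{equation}\label{id2}
\int G_1mq\,\chi''\eta+\int(G_1+qG_0)m\,\chi'\partial_\nu\eta+\int\chi G_0m\,\big(D^2\eta\,\nu\cdot\nu+\partial_\nu\nu\cdot D\eta\big).
\end{equation}

The terms containing $\partial_\nu\nu\cdot D\eta$ need one more integration by parts. For $g$ continuous on $[\frac9{10},1]$, let $P(q)=-q\int_q^1g(s)s^{-2}ds$, so that $qP'-P=g$. Outside $\mathcal S$, a direct computation gives
$$
\dive\big(\chi P(q)(D\eta-\nu\,\partial_\nu\eta)\big)=\chi g\,\partial_\nu\nu\cdot D\eta+\chi P\big(\Delta\eta-D^2\eta\,\nu\cdot\nu-\partial_\nu\eta\,\tr A\big).
$$
If $g$ vanishes near $1$, the vector field on the left has compact support outside $\mathcal S$, and so
\begin{equation}\label{id3}
\int\chi g\,\partial_\nu\nu\cdot D\eta=-\int\chi P\big(\Delta\eta-D^2\eta\,\nu\cdot\nu-\partial_\nu\eta\,\tr A\big).
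\end{equation}
Both integrands vanish a.e. on $\mathcal S$ for any $g$. By dominated convergence, \eqref{id3} therefore holds for every continuous $g$. We take $g=m(1+G_0)$, for which $|P|\le Cw$.

Now insert \eqref{id2} and \eqref{id3} into \eqref{id1}. We have $|D^2\eta|\le C\psi^2$, and Young's inequality gives $Cw|A||D\eta|\le\frac12m|A|^2\eta+C'w^2\psi^2$ with $C'$ universal. Thus
$$
\int G_1mq\,\chi''\eta+\int(G_1+qG_0)m\,\chi'\partial_\nu\eta+\frac12\int\chi\eta\,m|A|^2\le C\int\chi\,w\psi^2 .
$$
By the coarea formula and $\int_{\Sigma_t}w\psi^2\le C\sqrt{I(t)}$, this is \eqref{ode}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:level}]
By \eqref{ode}, the function $I'-R-C\int_0^t\sqrt I$ is nonincreasing. In particular, $I$ is locally Lipschitz. We claim that
\begin{equation}\label{gl}
|I'|\le CI^{3/4}\quad\text{a.e. in }(-\tfrac12,\tfrac12).
\end{equation}
This is clear where $I=0$. Consider a Lebesgue point $t_0$ of $I'$ with $I_0=I(t_0)>0$, and write $I'(t_0)=-\Lambda I_0^{3/4}$. Fix a universal $c_0$ with $c_0I_0^{1/4}<\frac12$. For $t_0<t<t_0+c_0I_0^{1/4}$, and as long as $I\le2I_0$, \eqref{ode} and \eqref{R} give
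$$
I'(t)\le(C_1-\Lambda)I_0^{3/4}
$$
a.e., with $C_1$ universal. If $\Lambda>C_1$, then $I$ decreases, so this bound holds on the whole interval. Since $I\ge0$, we conclude that $\Lambda\le C_1+1/c_0$. The substitution $t\mapsto-t$, $R\mapsto-R$ preserves \eqref{R} and \eqref{ode} and gives the opposite bound. This proves \eqref{gl}.

The hypothesis gives $I(0)\le Ch^2$, and $I^{1/4}$ is Lipschitz by \eqref{gl}. Hence $I\le Ch^2$ for $|t|\le4\sqrt h$, which is the first estimate. On the same interval $|I'-R|\le Ch^{3/2}$. Test \eqref{ode} with a cutoff that equals $1$ on $[-3\sqrt h,3\sqrt h]$, is supported in $(-4\sqrt h,4\sqrt h)$, and has derivative $O(h^{-1/2})$. This gives $\int_{-3\sqrt h}^{3\sqrt h}J\,dt\le Ch^{3/2}$, which is the second estimate.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ber54} L. Bers, Existence and uniqueness of a subsonic flow past a given profile, Comm. Pure Appl. Math. \textbf{7} (1954) 441--504.

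\bibitem{Ber58} L. Bers, Mathematical Aspects of Subsonic and Transonic Gas Dynamics, Wiley, New York, 1958.

\bibitem{Bre02} H. Brezis, How to recognize constant functions. Connections with Sobolev spaces, Russian Math. Surveys \textbf{57} (2002) 693--708.

\bibitem{CV10} L. Caffarelli and A. Vasseur, Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation, Ann. of Math. \textbf{171} (2010) 1903--1930.

\bibitem{CDSW07} G.-Q. Chen, C. M. Dafermos, M. Slemrod and D. Wang, On two-dimensional sonic-subsonic flow, Comm. Math. Phys. \textbf{271} (2007) 635--647.

\bibitem{CHW16} G.-Q. Chen, F. Huang and T.-Y. Wang, Subsonic-sonic limit of approximate solutions to multidimensional steady Euler equations, Arch. Ration. Mech. Anal. \textbf{219} (2016) 719--740.

\bibitem{CF14} M. Colombo and A. Figalli, Regularity results for very degenerate elliptic equations, J. Math. Pures Appl. \textbf{101} (2014) 94--117.

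\bibitem{DS10} D. De Silva and O. Savin, Minimizers of convex functionals arising in random surfaces, Duke Math. J. \textbf{151} (2010) 487--532.

\bibitem{DGV12} E. DiBenedetto, U. Gianazza and V. Vespri, Harnack's Inequality for Degenerate and Singular Parabolic Equations, Springer, New York, 2012.

\bibitem{DO93} G.-C. Dong and B. Ou, Subsonic flows around a body in space, Comm. Partial Differential Equations \textbf{18} (1993) 355--379.

\bibitem{DXY11} L. Du, Z. Xin and W. Yan, Subsonic flows in a multi-dimensional nozzle, Arch. Ration. Mech. Anal. \textbf{201} (2011) 965--1012.

\bibitem{EG} L. C. Evans and R. F. Gariepy, Measure Theory and Fine Properties of Functions, CRC Press, Boca Raton, 1992.

\bibitem{FZ23} Y. Fang and C. Zhang, Regularity for quasi-linear parabolic equations with nonhomogeneous degeneracy or singularity, Calc. Var. Partial Differential Equations \textbf{62} (2023), Art. 2.

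\bibitem{FG57} R. Finn and D. Gilbarg, Three-dimensional subsonic flows, and asymptotic estimates for elliptic partial differential equations, Acta Math. \textbf{98} (1957) 265--296.

\bibitem{GS54} D. Gilbarg and M. Shiffman, On bodies achieving extreme values of the critical Mach number, I, J. Rational Mech. Anal. \textbf{3} (1954) 209--230.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, Berlin, 1983.

\bibitem{HP85} M. A. Herrero and M. Pierre, The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$, Trans. Amer. Math. Soc. \textbf{291} (1985) 145--158.

\bibitem{HWW11} F. Huang, T. Wang and Y. Wang, On multi-dimensional sonic-subsonic flow, Acta Math. Sci. Ser. B \textbf{31} (2011) 2131--2140.

\bibitem{IJS19} C. Imbert, T. Jin and L. Silvestre, H\"older gradient estimates for a class of singular or degenerate parabolic equations, Adv. Nonlinear Anal. \textbf{8} (2019) 845--867.

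\bibitem{JS17} T. Jin and L. Silvestre, H\"older gradient estimates for parabolic homogeneous $p$-Laplacian equations, J. Math. Pures Appl. \textbf{108} (2017) 63--87.

\bibitem{LL24} T. Lacombe and X. Lamy, On $C^1$ regularity for degenerate elliptic equations in the plane, arXiv:2407.00775.

\bibitem{LT26} X. Lamy and R. Tione, Hyperbolic regularization effects for degenerate elliptic equations, arXiv:2601.04753.

\bibitem{LS09} V. Liskevich and I. I. Skrypnik, H\"older continuity of solutions to an anisotropic elliptic equation, Nonlinear Anal. \textbf{71} (2009) 1699--1708.

\bibitem{Moo20} C. Mooney, Minimizers of convex functionals with small degeneracy set, Calc. Var. Partial Differential Equations \textbf{59} (2020), Art. 74.

\bibitem{Shi52} M. Shiffman, On the existence of subsonic flows of a compressible fluid, J. Rational Mech. Anal. \textbf{1} (1952) 605--652.

\bibitem{SZ98} P. Sternberg and K. Zumbrun, A Poincar\'e inequality with applications to volume-constrained area-minimizing surfaces, J. Reine Angew. Math. \textbf{503} (1998) 63--85.

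\bibitem{WX13} C. Wang and Z. Xin, On a degenerate free boundary problem and continuous subsonic-sonic flows in a convergent nozzle, Arch. Ration. Mech. Anal. \textbf{208} (2013) 911--975.

\bibitem{WX16} C. Wang and Z. Xin, On sonic curves of smooth subsonic-sonic and transonic flows, SIAM J. Math. Anal. \textbf{48} (2016) 2414--2453.

\bibitem{WX21} C. Wang and Z. Xin, Regular subsonic-sonic flows in general nozzles, Adv. Math. \textbf{380} (2021), 107578.

\bibitem{XX07} C. Xie and Z. Xin, Global subsonic and subsonic-sonic flows through infinitely long nozzles, Indiana Univ. Math. J. \textbf{56} (2007) 2991--3023.

\end{thebibliography}
\end{document}
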